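\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bW}{\mathbf W}
\newcommand{\St}{\mathsf S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}

\title{Second sound in the XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Hamiltonian rotors on $\Z^d$, at a fixed positive temperature, perturbed by a noise that conserves energy and angular momentum and whose intensity may vanish in the limit. We prove that, at the Euler scale, the stationary fluctuations of the angular momentum converge to the solution of a wave equation. For the XY model, we show that the squared speed of the waves is the helicity modulus, as predicted by Halperin and Hohenberg in 1969. In dimension two the speed is positive exactly in the Berezinskii-Kosterlitz-Thouless phase, critical point included. In higher dimension it is positive in the whole ordered phase. The convergence requires no convexity, spectral gap or decay of correlations.
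\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the large scale dynamics of systems with a continuous symmetry. The basic example is the XY model with inertia: every site $x\in\Z^d$ carries an angle $\theta_x$ and an angular momentum $p_x$, and
\begin{equation}\label{Eq:Newton}
\dot\theta_x=p_x\;,\qquad \dot p_x=\sum_{y\sim x}\sin(\theta_y-\theta_x)\;.
\end{equation}
Energy and angular momentum are conserved, and their currents have mean zero in equilibrium. The usual Boltzmann-Gibbs principle, which replaces a current by its projection on the conserved fields, therefore suggests that nothing moves when space and time are rescaled by the same factor. This is indeed what one expects in dimension one~\cite{Spohn} or at high temperature.

At low temperature the prediction is different. According to the hydrodynamic theory of Halperin and Hohenberg~\cite{HH}, see~\cite{NF} for dimension two, the gradient of a coarse-grained angle behaves like one more conserved field, and the density $P$ of angular momentum solves
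\begin{equation}\label{Eq:Wave}
\partial_t^2P=\Upsilon\,\Delta P\;.
\end{equation}
Here $\Upsilon$ is a static quantity, the helicity modulus~\cite{FBJ}, which measures the cost in free energy of twisting the boundary condition. These waves are the spin waves of a planar magnet, and the counterpart of second sound in superfluid helium. We refer to~\cite{DLL,Hiura} for numerical and heuristic studies of transport in the two phases.

To our knowledge, \eqref{Eq:Wave} has not been derived from a microscopic dynamics of this model at a fixed positive temperature. Rigorous derivations of Euler equations usually add a conservative noise to the Hamiltonian flow, following~\cite{OVY}. For anharmonic chains, the hydrodynamic limit was obtained in this way by Braxmeier-Even and Olla~\cite{EO}. The result closest to ours is the convergence of their equilibrium fluctuations, due to Olla and Xu~\cite{OX}. In these two works the invariant measure is a product, and the field that drives the momentum is the stretch, an explicit conserved quantity. Both features are lost for \eqref{Eq:Newton}. Correlations decay slowly, and the gradient of the angle is not conserved, since vortices are present at every positive temperature. The Gaussian scaling limits that we know of for the XY model, such as~\cite{NW,OpenAI}, concern its Gibbs measure only.\\

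In the present paper we derive \eqref{Eq:Wave}. We rescale space and time by $\eps$, and we let neighbouring rotors exchange their momenta at a rate $\gamma$ such that $\eps\ll\gamma\ll\eps^{-1}$. In particular $\gamma$ may be fixed, or tend to $0$. Theorem~\ref{Th:Main} shows that the stationary fluctuations of the momentum converge to the solution of a wave equation, and that the energy fluctuations do not move. It holds in every dimension, at every temperature and for every smooth even interaction, and the speed is given by a variational formula. For the XY model, Theorem~\ref{Th:XY} identifies the squared speed with the helicity modulus. It also shows that the speed vanishes when the susceptibility is finite, that this is the only case where it vanishes if $d=2$, and that it is at least the spontaneous magnetization if $d\ge3$.

The main difficulty is to find the missing conserved field. We define it as the image of the torque under a resolvent of an auxiliary reversible dynamics, and we compute its time derivative through an integration by parts. This leads to the Helffer-Sj\"ostrand operator~\cite{HS}, whose homogenization was carried out for strictly convex potentials by Naddaf and Spencer~\cite{NS} and by Giacomin, Olla and Spohn~\cite{GOS}. Our potential is periodic, so that the conductances in this operator take both signs. The operator is nevertheless non-negative, and this turns out to be enough. Resolvents and integration by parts were used in place of the Boltzmann-Gibbs principle in~\cite{Zam,LLTZ}. Compactness comes there from a contraction property of the dynamics, which is not available for rotors.\\

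Several questions remain. First, we need the noise: without it we only show, in Section~\ref{Sec:NoNoise}, that the momentum does move at the Euler scale. Second, for the order parameter we identify the limit of the time increments, and not that of the field at a fixed time. Third, for $d\ge3$ we do not decide whether the speed vanishes when the susceptibility is infinite and the magnetization is zero. This case is expected to reduce to the critical point.

\subsection*{Organization of the paper}
Section~\ref{Sec:Hom} establishes an abstract convergence theorem for resolvents. We use it in Section~\ref{Sec:Rotors} to obtain the wave equation for a general interaction. Section~\ref{Sec:XY} deals with the speed in the XY model, and Section~\ref{Sec:NoNoise} with the deterministic dynamics.

\section{A homogenization theorem without ellipticity}\label{Sec:Hom}

This section deals with the bottom of the spectrum of a family of operators that depends on a real parameter $t$, which will later be a wave number. The point of view is that of Birman and Suslina~\cite{BS}. However, $0$ need not be isolated in the spectrum, and the kernel may have infinite dimension.

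\subsection*{Assumptions}
Let $\mathcal H$ be a complex Hilbert space, with an inner product that is linear in the second variable. Let $b_0$ be a closed, non-negative Hermitian form with dense domain $W$. We are given bounded self-adjoint operators $V_t$, $t\in\R$, and we set $b_t(w,w')=b_0(w,w')+\la w,V_tw'\ra$ and $b_t(w)=b_t(w,w)$.

\begin{assumption}[Regularity]\label{Ass:Reg}
As $t\to0$, $V_t=tB_1+t^2B_2+O(|t|^3)$ in operator norm, for some bounded self-adjoint operators $B_1,B_2$.
\end{assumption}

\begin{assumption}[Positivity]\label{Ass:Pos}
The form $b_t$ is non-negative for every $t\in\R$.
\end{assumption}

\subsection*{The effective operator}
Let $N=\{v\in W:b_0(v)=0\}$, a closed subspace of $\mathcal H$. For $v\in N$ and $\chi\in W$,
\begin{gather*}
b_t(v+t\chi)=t\la v,B_1v\ra+t^2q(v,\chi)+O(|t|^3)\;,\\
q(v,\chi):=\la v,B_2v\ra+2\,\mathrm{Re}\la\chi,B_1v\ra+b_0(\chi)\;.
\end{gather*}
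Positivity for both signs of $t$ forces $\la v,B_1v\ra=0$ and $q(v,\chi)\ge0$. Multiplying $\chi$ by scalars, we get $|\la\chi,B_1v\ra|^2\le\|B_2\|\,\|v\|^2\,b_0(\chi)$. Hence there is a unique $\chi_v$ in the completion of $W/N$ for the norm $b_0^{1/2}$ such that
$$b_0(w,\chi_v)=-\la w,B_1v\ra\;,\qquad\forall w\in W\;.$$
It is linear in $v$, and $b_0(\chi_v)\le\|B_2\|\,\|v\|^2$. We define a bounded self-adjoint operator $\Gamma$ on $N$ by $\la w,\Gamma v\ra=\la w,B_2v\ra-b_0(\chi_w,\chi_v)$. Then
\begin{equation}\label{Eq:q}
q(v,\chi)=\la v,\Gamma v\ra+b_0(\chi-\chi_v)\;,
\end{equation}
so that $\la v,\Gamma v\ra=\inf_\chi q(v,\chi)$ and $0\le\Gamma\le\|B_2\|$.

Fix $v\in N$ and $K\ge1$. For $t>0$, let $u_t\in W$ be the solution of the resolvent equation
\begin{equation}\label{Eq:Resolv}
t^{-2}b_t(w,u_t)+K\la w,u_t-v\ra=0\;,\qquad\forall w\in W\;.
\end{equation}
By the spectral theorem, $\|u_t-v\|\le\|v\|$ and $t^{-2}b_t(u_t)\le K\|v\|^2$.

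\begin{theorem}\label{Th:Hom}
Under Assumptions~\ref{Ass:Reg} and~\ref{Ass:Pos}, $u_t$ converges in norm to $K(K+\Gamma)^{-1}v$ as $t\downarrow0$. In addition, there is a constant $M$, depending only on an upper bound on $\|B_2\|$, such that for all $\chi\in W$
$$\limsup_{t\downarrow0}t^{-2}b_t(v+t\chi-u_t)\le M\big(b_0(\chi-\chi_v)+K^{-1}\|v\|^2\big)\;.$$
\end{theorem}

\begin{proof}
We have $b_0=2b_t-b_{2t}+2t^2\la\cdot,B_2\cdot\ra+O(t^3)$. Since $b_{2t}\ge0$, for $t$ small enough
\begin{equation}\label{Eq:Compare}
b_0(w)\le2b_t(w)+(2\|B_2\|+1)t^2\|w\|^2\;,\qquad\forall w\in W\;.
\end{equation}
This inequality is our substitute for ellipticity. Take $u\in N$ and $\chi\in W$, and set
$$\alpha=b_0(\chi-\chi_u)^{1/2}\;,\quad w_t=u+t\chi-u_t\;,\quad e_t^2=t^{-2}b_t(w_t)+K\|w_t\|^2\;.$$
Note that $e_t$ stays bounded as $t\downarrow0$. By \eqref{Eq:Resolv} and the definition of $\chi_u$,
\begin{align*}
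e_t^2&=t^{-2}b_t(w_t,u+t\chi)+K\la w_t,u+t\chi-v\ra\\
&=t^{-1}b_0(w_t,\chi-\chi_u)+\la w_t,B_2u+B_1\chi+K(u-v)\ra+O(t)\;.
\end{align*}
By \eqref{Eq:Compare}, the first term has modulus at most $M\alpha e_t$, where the value of $M$ may change from line to line. Choose a sequence along which $e_t$ tends to $e:=\limsup e_t$ and $w_t$ converges weakly to some $w$. Then $\sqrt K\|w\|\le e$. Moreover $b_0(w_t)=O(t^2)$ by \eqref{Eq:Compare}, and a closed form is weakly lower semicontinuous, so that $w\in N$. Consequently
$$\la w,B_2u+B_1\chi\ra=\la w,\Gamma u\ra-b_0(\chi_w,\chi-\chi_u)\;,$$
and we obtain
$$e\le M\alpha+K^{-1/2}\|\Gamma u+K(u-v)\|\;.$$
The choice $u=v$ gives the second assertion. For $u=K(K+\Gamma)^{-1}v$ the last term vanishes, so that $\limsup\|u-u_t\|\le M\alpha$. Since $\alpha$ can be made arbitrarily small, the first assertion follows.
\end{proof}

\section{The rotor lattice}\label{Sec:Rotors}

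\subsection{Model and notations}
Fix $d\ge1$, $\beta>0$ and a smooth even function $U:\R/2\pi\Z\to\R$. We write $\nabla_j\theta_x=\theta_{x+e_j}-\theta_x$ and $\partial_x=\partial/\partial\theta_x$. The formal potential energy is $H=\sum_{x,j}U(\nabla_j\theta_x)$. Translations act on functions by $\tau_xF(\theta)=F(\theta_{x+\cdot})$.

Throughout this section, $\mu$ is a Gibbs measure for $\beta H$ which is translation invariant, ergodic, and invariant under $\theta\mapsto-\theta$. We let $\nu$ be the product of $\mu$ with the law of i.i.d.~centered Gaussian momenta of variance $1/\beta$. Unless stated otherwise, norms and inner products are those of $L^2$, and $C$ denotes a constant that does not depend on the scaling parameter.

The dynamics has generator $A+\gamma S$, where
\begin{gather*}
A=\sum_x\Big(p_x\partial_x-\partial_xH\,\frac{\partial}{\partial p_x}\Big)\;,\\
SF(\theta,p)=\sum_{x,j}\big(F(\theta,p^{x,x+e_j})-F(\theta,p)\big)\;,
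\end{gather*}
and $p^{x,y}$ is obtained from $p$ by exchanging $p_x$ and $p_y$. It starts from $\nu$.

Let us recall its construction. If only the rotors of a finite box $\Lambda$ move and exchange, then $\nu$ is invariant and time reversal changes $A$ into $-A$. Run the dynamics of two boxes $\Lambda\subset\Lambda'$ with the same clocks and initial data. Let $a_x(t)$ be the expected supremum over $[0,t]$ of the distance between their states at $x$. It is bounded uniformly in $x,\Lambda,\Lambda'$, and in the interior of $\Lambda$ it satisfies $a_x(t)\le C_\gamma\int_0^t\sum_{|y-x|\le1}a_y(s)ds$. Iterating this bound gives convergence as $\Lambda\uparrow\Z^d$. Stationarity passes to the limit, and so do the forward and backward Dynkin formulae for smooth local functions that are polynomial in $p$.

We speed up time by $\eps^{-1}$, and we let $F_t$ denote the value of an observable $F$ at microscopic time $t/\eps$. We assume that $\gamma=\gamma(\eps)$ satisfies
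\begin{equation}\label{Eq:gamma}
\gamma/\eps\to\infty\;,\qquad\gamma\eps\to0\qquad\text{as }\eps\downarrow0\;.
\end{equation}
Dynkin's formula reads
\begin{equation}\label{Eq:Dynkin}
\begin{gathered}
F_t-F_0=\frac1\eps\int_0^t(AF+\gamma SF)_s\,ds+M_t\;,\\
\|M_t\|^2=\frac{2\gamma t}\eps\la F,-SF\ra\;,
\end{gathered}
\end{equation}
where $M$ is a martingale. By truncation, it extends to sums of translates of a local function with rapidly decaying weights. Adding to it the same formula for the reversed process, as in~\cite{LZ}, we get
\begin{equation}\label{Eq:LZ}
\Big\|\int_0^t(SF)_s\,ds\Big\|^2\le\frac{2\eps t}\gamma\la F,-SF\ra\;.
\end{equation}

For $f$ in the real Schwartz space $\cS$, set $f_\eps(x)=\eps^{d/2}f(\eps x)$. The fluctuation fields of the momentum, of the order parameter and of the energy are
\begin{gather*}
P^\eps(f)=\sum_xf_\eps(x)p_x\;,\qquad\Theta^\eps(f)=\eps\sum_xf_\eps(x)\sin\theta_x\;,\\
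\cE^\eps(f)=\sum_xf_\eps(x)\big(\mathsf e_x-\nu(\mathsf e_x)\big)\;,\qquad\mathsf e_x=\frac{p_x^2}2+\frac12\sum_{y\sim x}U(\theta_y-\theta_x)\;.
\end{gather*}
We write $D_jf$ for the partial derivatives of $f$, and $\cS_0$ for the set of $f\in\cS$ whose Fourier transform $\hat f$ has compact support. If $f\in\cS_0$ and $\eps$ is small enough in terms of this support, Poisson summation gives $\sum_xf_\eps(x)e^{-\ii k\cdot x}=\eps^{-d/2}\hat f(k/\eps)$ on $[-\pi,\pi]^d$. The factor $(2\pi)^{-d}$ is included in the Lebesgue measure of all Fourier variables.

\subsection{The wave equation}
Let $\cC$ be the space of smooth local functions of $\theta$. Let $W\subset L^2(\mu)$ be its closure for the norm $(\|F\|^2+\sum_x\|\partial_xF\|^2)^{1/2}$. A \emph{vector field} is an element $\eta=(\eta_x)_x$ of $\ell^2(\Z^d;L^2(\mu))$, for instance the gradient $\partial F$ of some $F\in W$. We set $\bW=\ell^2(\Z^d;W)$. If $\eta$ has finitely many non-zero components, all in $\cC$, we define
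$$\partial^*\eta=\sum_x\big(\beta\eta_x\partial_xH-\partial_x\eta_x\big)\;,\qquad\text{so that}\qquad\la F,\partial^*\eta\ra=\la\partial F,\eta\ra\;.$$
Since $\partial_y\partial^*\eta=\partial^*(\partial_y\eta)+\beta\sum_x\eta_x\partial_x\partial_yH$, two integrations by parts yield Bochner's identity
\begin{equation}\label{Eq:Bochner}
\begin{split}
\cB(\eta)&:=\sum_{x,y}\|\partial_y\eta_x\|^2+\beta\sum_{x,j}\mu\big(U''(\nabla_j\theta_x)|\nabla_j\eta_x|^2\big)\\
&=\|\partial^*\eta\|^2+\frac12\sum_{x,y}\|\partial_y\eta_x-\partial_x\eta_y\|^2\;.
\end{split}
\end{equation}
As $U''$ is bounded, $\cB(\eta)+\|\eta\|^2$ is equivalent to $\|\eta\|^2_{\bW}$. Hence $\partial^*$ and \eqref{Eq:Bochner} extend to $\bW$ by continuity.

The Bloch transform $\hat\eta(k)=\sum_xe^{-\ii k\cdot x}\tau_{-x}\eta_x$ is unitary from the space of vector fields onto $L^2([-\pi,\pi]^d;L^2(\mu))$, and from $\bW$ onto $L^2([-\pi,\pi]^d;W)$. It turns $\nabla_j$ into $T_j(k)=e^{\ii k_j}\tau_{e_j}-1$. Therefore $\cB(\eta)=\int b_k(\hat\eta(k))dk$, where
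$$b_k(w)=\sum_y\|\partial_yw\|^2+\beta\sum_j\mu\big(U''(\nabla_j\theta_0)|T_j(k)w|^2\big)\;,\qquad w\in W\;.$$
Since $\cB\ge0$ and $k\mapsto b_k(w)$ is continuous, $b_k\ge0$ for all $k$. So for every $\kappa\in\R^d$, the forms $(b_{t\kappa})_{t\in\R}$ satisfy Assumptions~\ref{Ass:Reg} and~\ref{Ass:Pos} on $L^2(\mu)$. We call $\Gamma_\kappa$ their effective operator.

The constant function $1$ belongs to $N$. For real $\chi$, expanding $b_{t\kappa}(1+\ii t\chi)$ shows that $q(1,\ii\chi)$ equals
$$q_\kappa(\chi):=\sum_y\|\partial_y\chi\|^2+\beta\sum_j\mu\big(U''(\nabla_j\theta_0)(\kappa_j+\tau_{e_j}\chi-\chi)^2\big)\;.$$
An imaginary part $\chi'$ in $\chi$ would only add $b_0(\chi')\ge0$. Consequently
\begin{equation}\label{Eq:Upsilon}
\Upsilon(\kappa):=\frac1\beta\inf_{\chi\in\cC\text{ real}}q_\kappa(\chi)=\frac1\beta\la1,\Gamma_\kappa1\ra\;.
\end{equation}
The operator $B_1$ and the corrector $\chi_v$, $v=1$, are linear in $\kappa$, while $B_2$ is quadratic. Hence $\Upsilon$ is a non-negative quadratic form. The functional $q_\kappa$ is convex and invariant under $\chi\mapsto\chi(-\,\cdot)$, so the infimum can be restricted to even functions. Take almost optimal functions $\chi^j$ for $\kappa=e_j$. By \eqref{Eq:q} and linearity, for every $\alpha>0$ we find real even $\chi^1,\dots,\chi^d\in\cC$ such that
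\begin{equation}\label{Eq:Corrector}
q_\kappa(\kappa\cdot\chi)\le\beta\Upsilon(\kappa)+\alpha|\kappa|^2\;,\qquad\forall\kappa\in\R^d\;.
\end{equation}

Let $\omega$ be the Fourier multiplier $\sqrt{\Upsilon(\kappa)}$. Our limit is the centered Gaussian process $(P_t)_{t\ge0}$, with values in $\cS'$, whose covariance is
\begin{equation}\label{Eq:Cov}
\mathbb E\big[P_s(f)P_t(g)\big]=\beta^{-1}\big\la f,\cos((t-s)\omega)g\big\ra\;.
\end{equation}
It is stationary, it is a white noise at each time, and it solves $\partial_t^2P=-\omega^2P$.

\subsection{The slow part of the torque}
The operator $\cL=\partial^*\partial$ is, up to a sign, the generator of the overdamped Langevin dynamics. For any Gibbs measure of a smooth finite range interaction on a product of compact manifolds, it is essentially self-adjoint on $\cC$, see~\cite{AKR}. For $f\in\cS_0$ and $K\ge1$ we set $\lambda=K\eps^2$ and
\begin{gather*}
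X(f)=\eps^{-1}\partial^*f_\eps\;,\qquad G(f)=\lambda(\lambda+\cL)^{-1}X(f)\;,\\
Z(f)=\eps^{-1}\partial G(f)\;.
\end{gather*}
We do not display the dependence on $\eps$ and $K$. Note that $\eps^{-1}AP^\eps(f)=-\beta^{-1}X(f)$. By \eqref{Eq:Bochner},
\begin{equation}\label{Eq:BoundG}
\|G(f)\|^2\le\|X(f)\|^2=\eps^{-2}\cB(f_\eps)\le C\|Df\|^2\;.
\end{equation}
The function $G(f)$ is the missing conserved field. The next proposition identifies its gradient, and shows that the rest of the torque is close to the divergence of a local vector field.

\begin{proposition}\label{Prop:Slow}
Let $f\in\cS_0$.
\begin{enumerate}
\item The map $\kappa\mapsto\eps^{d/2}\hat Z(\eps\kappa)$ vanishes outside the support of $\hat f$, and converges in $L^2$ as $\eps\downarrow0$ to $\hat f(\kappa)z_K(\kappa)$, where $z_K(\kappa)=K\Gamma_\kappa(K+\Gamma_\kappa)^{-1}1$. The mean $\mu(z_K(\kappa))$ is non-negative and increases to $\beta\Upsilon(\kappa)$ as $K\uparrow\infty$.
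\item Let $\chi^1,\dots,\chi^d$ satisfy \eqref{Eq:Corrector} and set $\zeta_x=\sum_j(D_jf)_\eps(x)\tau_x\chi^j$. Then
$$\limsup_{\eps\downarrow0}\|X(f)+\partial^*\zeta-G(f)\|^2\le C_f(\alpha+K^{-1})\;,$$
where $C_f$ does not depend on $\alpha$, $\chi$ and $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a resolvent equation for vector fields.}
Set $F=(\lambda+\cL)^{-1}\partial^*f_\eps$ and $\eta=f_\eps-\partial F$. Choose $F_n\in\cC$ that converge to $F$ in the graph norm of $\cL$. The last sum in \eqref{Eq:Bochner} vanishes for gradients, so that $\cB(\partial F_n-\partial F_{n'})=\|\cL(F_n-F_{n'})\|^2$. Hence $\partial F_n\to\partial F$ in $\bW$. It follows that $\eta\in\bW$, that $\partial_y\eta_x=\partial_x\eta_y$, and that
$$\partial^*\eta=\lambda F=\eps G(f)\;,\qquad Z(f)=K(f_\eps-\eta)\;.$$
Polarizing \eqref{Eq:Bochner}, we find for all $\eta'\in\bW$
$$\cB(\eta',\eta)=\la\partial^*\eta',\lambda F\ra=\lambda\la\eta',f_\eps-\eta\ra\;.$$
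This equation has a unique solution in $\bW$, which can be computed after the Bloch transform:
$$\hat\eta(\eps\kappa)=\eps^{-d/2}\hat f(\kappa)\,u_\eps(\kappa)\;,$$
where $u_\eps(\kappa)$ solves \eqref{Eq:Resolv} for the forms $b_{t\kappa}$, with $t=\eps$ and $v=1$.

\emph{Step 2: passing to the limit.}
We have $\eps^{d/2}\hat Z(\eps\kappa)=\hat f(\kappa)K(1-u_\eps(\kappa))$ and $\|1-u_\eps(\kappa)\|\le1$. Theorem~\ref{Th:Hom} and dominated convergence give the limit in (1). The claim on the mean follows from the spectral theorem and \eqref{Eq:Upsilon}. Next, by \eqref{Eq:Bochner},
\begin{align*}
\|X(f)+\partial^*\zeta-G(f)\|^2&\le\eps^{-2}\cB(f_\eps+\eps\zeta-\eta)\\
&=\int|\hat f(\kappa)|^2\,\eps^{-2}b_{\eps\kappa}\big(1+\ii\eps\,\kappa\cdot\chi-u_\eps(\kappa)\big)d\kappa\;.
\end{align*}
For fixed $K$ and $\chi$, the integrand is bounded uniformly in $\eps$ and $\kappa$. By Theorem~\ref{Th:Hom}, \eqref{Eq:q} and \eqref{Eq:Corrector}, its limsup is at most $M|\hat f(\kappa)|^2(\alpha|\kappa|^2+K^{-1})$. Fatou's lemma concludes.
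\end{proof}

\subsection{Time averages}
Let $\cP\subset L^2(\nu)$ be the closed span of the functions
$$a(\theta)p_x\;,\qquad a(\theta)(p_x^2-\beta^{-1})\;,\qquad a(\theta)p_xp_y\quad(x\ne y)\;.$$
These three families are mutually orthogonal. On the first two, $S$ acts on the coefficients as the discrete Laplacian in $x$. On the third, it acts as the generator of two exclusion particles $\{x,y\}$. In particular $S$ is bounded on $\cP$, and \eqref{Eq:LZ} extends to all $F\in\cP$. For a bounded family $V=(V^\eps)_\eps$ in $\cP$ we introduce the seminorm
$$[V]=\lim_{r\to\infty}\limsup_{\eps\downarrow0}\|e^{rS}V^\eps\|\;.$$

\begin{lemma}\label{Lemma:Average}
Let $V$ be a bounded family in $\cP$.
\begin{enumerate}
\item For all $t\ge0$, $\limsup_{\eps\downarrow0}\|\int_0^tV^\eps_sds\|\le t\,[V]$.
\item Suppose that $V^\eps=\sum_xp_x\zeta^\eps_x$ or $V^\eps=\sum_x(p_x^2-\beta^{-1})\zeta^\eps_x$, where $\kappa\mapsto\eps^{d/2}\hat\zeta^\eps(\eps\kappa)$ is supported in a fixed compact set and converges in $L^2$ to some $z$. Then $[V]^2\le C\int|\mu(z(\kappa))|^2d\kappa$.
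\item Suppose that $V^\eps=\sum_{0<|x-y|\le R}p_xp_y\,a^\eps_{xy}(\theta)$ for a fixed $R$. Then $[V]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V^\eps=e^{rS}V^\eps-SF$ with $F=\int_0^re^{sS}V^\eps ds$. Since $\la F,-SF\ra\le r\|V^\eps\|^2$, the first assertion follows from \eqref{Eq:LZ}, \eqref{Eq:gamma} and stationarity.

In the second case, $e^{rS}$ multiplies $\hat\zeta^\eps(k)$ by $\exp(-r\sum_jT_j(k)^*T_j(k))$. This contraction is norm continuous in $k$. At $k=0$ it converges strongly, as $r\to\infty$, to the projection on translation invariant functions. By ergodicity this projection is $w\mapsto\mu(w)$, and (2) follows.

In the third case, let $\Pi$ be the projection on the pairs at distance at most $R$. By Schur's test, $\|e^{rS}\Pi\|^2=\|\Pi e^{2rS}\Pi\|$ is at most the largest probability that two exclusion particles, started within distance $R$, are within distance $R$ at time $2r$. Their difference, up to sign, is an irreducible symmetric Markov chain on an infinite set. This probability thus goes to $0$ as $r\to\infty$.
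\end{proof}

We deduce that divergences of local vector fields average out.

\begin{lemma}\label{Lemma:Fast}
Let $g\in\cS_0$, let $\chi\in\cC$ be real and even, and set $\zeta_x=g_\eps(x)\tau_x\chi$. Then $\int_0^t(\partial^*\zeta)_sds\to0$ in $L^2$ as $\eps\downarrow0$.
\end{lemma}

\begin{proof}
The function $F=\sum_xp_x\zeta_x$ is bounded in $\cP$. By \eqref{Eq:Dynkin} and \eqref{Eq:LZ}, $\int_0^t(AF)_sds$ has norm $O(\eps+\sqrt{\gamma\eps})$, which goes to $0$. On the other hand,
$$AF=-\beta^{-1}\partial^*\zeta+\sum_x(p_x^2-\beta^{-1})\,g_\eps(x)\,\tau_x\partial_0\chi+\sum_{x\ne y}p_xp_y\,\partial_y\zeta_x\;.$$
The function $\partial_0\chi$ is odd, so it has mean zero. By Lemma~\ref{Lemma:Average}, the time integrals of the last two sums vanish in the limit.
\end{proof}

\subsection{Identification of the limit}
For random variables that depend on $\eps$ and $K$, we write $Y\approx Y'$ if
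$$\lim_{K\to\infty}\limsup_{\eps\downarrow0}\|Y-Y'\|=0\;.$$

\begin{proposition}\label{Prop:FDD}
The finite dimensional marginals of $P^\eps$ converge to those of $P$.
\end{proposition}

\begin{proof}
Since $\|P^\eps_t(f)\|^2\to\beta^{-1}\|f\|^2$ for all $f\in\cS$, it suffices to consider test functions in $\cS_0$.

\emph{Step 1: a closed system.}
Apply \eqref{Eq:Dynkin} to $P^\eps(f)$. The term that involves $S$ has norm $O(\gamma\eps)$, and the martingale has variance $O(\gamma\eps)$. Proposition~\ref{Prop:Slow} (2), where $\alpha$ is arbitrary, and Lemma~\ref{Lemma:Fast} allow us to replace $X(f)$ by $G(f)$. Therefore
\begin{equation}\label{Eq:First}
P^\eps_t(f)\approx P^\eps_0(f)-\beta^{-1}\int_0^tG_s(f)ds\;.
\end{equation}
The noise does not act on the angles. For $F\in\cC$, the chain rule gives $F_t-F_0=\eps^{-1}\int_0^t(\sum_xp_x\partial_xF)_sds$, and this extends to $F\in W$ by density. In particular
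\begin{equation}\label{Eq:Chain}
G_t(f)-G_0(f)=\int_0^t\Big(\sum_xp_xZ_x(f)\Big)_sds\;.
\end{equation}
By Proposition~\ref{Prop:Slow} (1) and Lemma~\ref{Lemma:Average} (2),
$$\Big[\sum_xp_xZ_x(f)-\beta P^\eps(\omega^2f)\Big]^2\le C\int|\hat f|^2\,|\mu(z_K)-\beta\Upsilon|^2d\kappa\;,$$
which goes to $0$ as $K\to\infty$. Hence
\begin{equation}\label{Eq:Second}
G_t(f)\approx G_0(f)+\beta\int_0^tP^\eps_s(\omega^2f)ds\;.
\end{equation}

\emph{Step 2: solving the system.}
By \eqref{Eq:BoundG}, all the terms in \eqref{Eq:First} and \eqref{Eq:Second} are bounded in $L^2$, uniformly in $\eps$, $K$ and bounded $t$. Fatou's lemma thus allows us to integrate these relations in time, and
$$P^\eps_t(f)\approx P^\eps_0(f)-\beta^{-1}tG_0(f)-\int_0^t(t-s)P^\eps_s(\omega^2f)ds\;.$$
We iterate this relation $n$ times. Let $R$ be the maximum of $\sqrt\Upsilon$ on the support of $\hat f$. The remainder has norm at most $C(Rt)^{2n}/(2n)!$. The maps $P^\eps_0$ and $G_0$ are linear, and \eqref{Eq:BoundG} controls the tails of the resulting series uniformly in $\eps$ and $K$. Letting $n\to\infty$, we get
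\begin{equation}\label{Eq:Solution}
P^\eps_t(f)\approx P^\eps_0\big(\cos(t\omega)f\big)-\beta^{-1}G_0\Big(\frac{\sin(t\omega)}\omega f\Big)\;.
\end{equation}
Both multipliers are entire functions of $\Upsilon(\kappa)$, so they preserve $\cS_0$.

\emph{Step 3: Gaussianity.}
The two terms on the r.h.s.~of \eqref{Eq:Solution} are independent, since the first depends on the initial momenta and the second on the initial angles. Given $h\in\cS_0$, choose $t>0$ such that $t\sqrt\Upsilon<\pi$ on the support of $\hat h$. Then $h=\omega^{-1}\sin(t\omega)f$ for some $f\in\cS_0$. By stationarity, $P^\eps_t(f)$ and $P^\eps_0(\cos(t\omega)f)$ are both Gaussian. Their variances differ by $\beta^{-1}\|\sin(t\omega)f\|^2=\beta^{-1}\|\omega h\|^2$. Dividing characteristic functions in \eqref{Eq:Solution}, we obtain
\begin{equation}\label{Eq:GaussG}
\lim_{K\to\infty}\limsup_{\eps\downarrow0}\Big|\mu\big(e^{-\ii G(h)/\beta}\big)-e^{-\|\omega h\|^2/2\beta}\Big|=0\;.
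\end{equation}
Now take finitely many times $t_a$ and functions $f_a\in\cS_0$. Set $g=\sum_a\cos(t_a\omega)f_a$ and $h=\sum_a\omega^{-1}\sin(t_a\omega)f_a$. The variable $\sum_aP^\eps_{t_a}(f_a)$ does not depend on $K$. By \eqref{Eq:Solution} and \eqref{Eq:GaussG}, its characteristic function at $1$ converges to $\exp(-(\|g\|^2+\|\omega h\|^2)/2\beta)$. Finally,
$$\|g\|^2+\|\omega h\|^2=\sum_{a,a'}\big\la f_a,\cos((t_a-t_{a'})\omega)f_{a'}\big\ra\;,$$
in agreement with \eqref{Eq:Cov}.
\end{proof}

The other two fields are simpler. Set $m=\mu(\cos\theta_0)$. We have
$$\eps^{-1}A\Theta^\eps(f)-mP^\eps(f)=\sum_xp_xf_\eps(x)(\cos\theta_x-m)\;,$$
and
$$\eps^{-1}A\cE^\eps(f)=-\sum_{x,j}\frac{\nabla_jf_\eps(x)}\eps\,\frac{p_x+p_{x+e_j}}2\,U'(\nabla_j\theta_x)\;.$$
Recall that $U'$ is odd. For $f\in\cS_0$, both right hand sides are as in Lemma~\ref{Lemma:Average} (2) with $\mu(z)=0$. The noise does not act on $\Theta^\eps$, and its contribution to $\cE^\eps$ is negligible for the same reason as for $P^\eps$. Hence, in $L^2$ as $\eps\downarrow0$,
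\begin{equation}\label{Eq:Others}
\begin{gathered}
\Theta^\eps_t(f)-\Theta^\eps_0(f)-m\int_0^tP^\eps_s(f)ds\to0\;,\\
\cE^\eps_t(f)-\cE^\eps_0(f)\to0\;.
\end{gathered}
\end{equation}

\subsection{Tightness}
Let $f\in\cS$. In the decomposition \eqref{Eq:Dynkin} of $P^\eps(f)$, the martingale vanishes locally uniformly by Doob's inequality. The integrand is stationary and, by \eqref{Eq:Bochner}, bounded in $L^2$. The increment of its integral over $[s,t]$ thus has second moment at most $C|t-s|^2$. By Kolmogorov's criterion $P^\eps(f)$ is tight, with continuous limit points. Mitoma's theorem~\cite{Mitoma} then gives the tightness of $P^\eps$.

The results of this section can be summarized as follows.

\begin{theorem}\label{Th:Main}
Let $U$ be smooth and even, and let $\mu$ be a translation invariant ergodic Gibbs measure which is invariant under $\theta\mapsto-\theta$. Start the dynamics from $\nu$ and assume \eqref{Eq:gamma}. Then $P^\eps$ converges in law in $\mathbb D([0,\infty),\cS')$ to the Gaussian process with covariance \eqref{Eq:Cov}, where $\Upsilon$ is given by \eqref{Eq:Upsilon}. Moreover, \eqref{Eq:Others} holds for all $f\in\cS_0$ and $t\ge0$.
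\end{theorem}

\section{The XY model}\label{Sec:XY}

We now take $U=-\cos$. Our goal is to identify $\Upsilon$ and to determine when it vanishes.

\subsection{Classical facts}
For a finite set $\Lambda$ and a boundary condition $\xi$, we let $\cZ^\xi_\Lambda$ and $\mu^\xi_\Lambda$ be the partition function and the Gibbs measure. External fields always point in the direction $\theta=0$. We use the following results.
\begin{enumerate}
\item[(F1)] For integer vectors $n,n'$, the functions $\cos(n\cdot\theta)$ and $\cos(n'\cdot\theta)$ are positively correlated whenever the couplings and fields are non-negative. Their means thus increase with these parameters~\cite{Ginibre}. In particular, $\mu^0_\Lambda$ converges as $\Lambda\uparrow\Z^d$ to a Gibbs measure $\mu$, and the mean of $\cos(\theta_0-\theta_x)$ with free boundary condition increases to a limit $\mathsf g(x)$.
\item[(F2)] For $x\ne y$, the mean of $\sin\theta_x\sin\theta_y$ decreases with the fields~\cite{Dunlop}, see also~\cite[Thm~1.1]{BLU}. Hence $\mu^0_\Lambda(\sin\theta_x\sin\theta_y)\le\mathsf g(x-y)$ for all $x,y\in\Lambda$.
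\item[(F3)] The set of $\beta$ such that $\sum_x\mathsf g(x)<\infty$ is an open interval $(0,\beta_c)$, on which $\mathsf g$ decays exponentially~\cite{Simon,Lieb,Rivasseau}. For $d\ge2$, $\beta_c$ is finite~\cite{FS}.
\item[(F4)] For $d\ge3$, $m=\mu(\cos\theta_0)$ is positive for large $\beta$, and for all $\beta$ the infrared bound $\|\sum_x\varphi(x)\sin\theta_x\|^2\le\beta^{-1}\la\varphi,(-\Delta)^{-1}\varphi\ra$ holds under $\mu$, with $\Delta$ the discrete Laplacian~\cite{FSS}.
\end{enumerate}
The bound in (F4) is proved for periodic states, possibly with a positive field. For almost every value of the field, the translation invariant Gibbs measure is unique~\cite{MMP}. By (F1) it converges to $\mu$ as the field decreases to $0$, so the bound carries over to $\mu$.

The measure $\mu$ is invariant under the symmetries of $\Z^d$ and under $\theta\mapsto-\theta$. It is also mixing. Indeed, by (F1) the two numbers $\mu(\cos(n\cdot\theta\pm n'\cdot\theta_{x+\cdot}))$ have an average at least $\mu(\cos n\cdot\theta)\,\mu(\cos n'\cdot\theta)$. Imposing zero boundary conditions on two large disjoint boxes shows that the limsup of each, as $|x|\to\infty$, is at most this product.

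Theorem~\ref{Th:Main} thus applies to $\mu$. By cubic symmetry $\Upsilon(\kappa)=\Upsilon|\kappa|^2$ for a number $\Upsilon\ge0$, and the limit solves \eqref{Eq:Wave}.

\subsection{Twisted partition functions}
Let $E_\Lambda$ be the set of edges that meet $\Lambda$, each with a fixed orientation, and let $\nabla_e$ be the increment along $e$. For $\varphi:\Z^d\to\R$, we define the stiffness
$$\St^\xi_\Lambda(\varphi)=-\frac{d^2}{ds^2}\Big|_{s=0}\log\cZ^{\xi+s\varphi}_\Lambda\;.$$
It only depends on the values of $\varphi$ outside $\Lambda$. Shifting the angles in $\Lambda$ by $s\varphi$, we find
\begin{equation}\label{Eq:Stiff}
\St^\xi_\Lambda(\varphi)=\beta\sum_{e\in E_\Lambda}\mu^\xi_\Lambda(\cos\nabla_e\theta)(\nabla_e\varphi)^2-\Var_{\mu^\xi_\Lambda}(Y)\;,
\end{equation}
where $Y=\beta\sum_{e\in E_\Lambda}\nabla_e\varphi\,\sin\nabla_e\theta$. The \emph{helicity modulus} of the box $\Lambda_n=\{1,\dots,n\}^d$ is
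$$\rho_n=\frac1{\beta n^d}\,\St^0_{\Lambda_n}(x\mapsto x_1)\;.$$

\begin{lemma}\label{Lemma:Stiff}
For all $\Lambda$, $\varphi$ and $\xi$:
\begin{enumerate}
\item $\St^\xi_\Lambda(\varphi)\le\St^0_\Lambda(\varphi)$.
\item $\exp(-\frac12\St^0_\Lambda(\varphi))\le\cZ^\varphi_\Lambda/\cZ^0_\Lambda\le1$.
\item If $\zeta$ is a smooth real vector field with $\zeta_x=0$ for $x\notin\Lambda$, then
$$\St^0_\Lambda(\varphi)\le\mu^0_\Lambda\Big(\sum_{x,y\in\Lambda}(\partial_y\zeta_x)^2+\beta\sum_{e\in E_\Lambda}(\nabla_e\varphi+\nabla_e\zeta)^2\cos\nabla_e\theta\Big)\;.$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\R^{E_\Lambda}$, let $\cZ(a)=\int\exp(\beta\sum_e\cos(\nabla_e\theta+a_e))d\theta$, where $\theta=0$ outside $\Lambda$. This is an even function of $a$. We have $\cZ^{\xi+s\varphi}_\Lambda=\cZ(a^\xi+s\nabla\varphi)$ with $a^\xi=\nabla(\xi\mathbf 1_{\Lambda^c})$. We use Ginibre's duplication~\cite{Ginibre}. The map $(u,v)\mapsto(u+v,u-v)$ preserves the Haar measure, so that
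$$\cZ(a+b)\cZ(a-b)=\iint e^{2\beta\sum_e\cos(\nabla_eu+a_e)\cos(\nabla_ev+b_e)}\,du\,dv\;.$$
Expanding the exponential shows that this is a positive semi-definite kernel in $(a,b)$. The Cauchy-Schwarz inequality, after a linear change of variables, gives
\begin{equation}\label{Eq:RSD}
\cZ(a)^2\,\cZ(b)^2\le\cZ(a+b)\,\cZ(a-b)\,\cZ(0)^2\;.
\end{equation}
This is the analogue of an inequality of Regev and Stephens-Davidowitz~\cite{RSD}. Taking $a=a^\xi$, $b=s\nabla\varphi$ and expanding the logarithm to second order in $s$ yields (1).

For $a=b$, we see that $\bar\cZ=\cZ/\cZ(0)$ satisfies $\bar\cZ(a)^4\le\bar\cZ(2a)$. Hence $\sup\bar\cZ\le1$, and $\bar\cZ(\nabla\varphi)\ge\bar\cZ(2^{-k}\nabla\varphi)^{4^k}$ for all $k\ge 1$. Letting $k\to\infty$ proves (2).

Finally, let $\partial^*$ be the divergence for $\mu^0_\Lambda$. Then
$$-\Var(Y)\le2\mu^0_\Lambda(Y\partial^*\zeta)+\mu^0_\Lambda\big((\partial^*\zeta)^2\big)\;.$$
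The first term equals $2\beta\sum_e\mu^0_\Lambda(\nabla_e\varphi\,\nabla_e\zeta\cos\nabla_e\theta)$. We bound the second using \eqref{Eq:Bochner}, which holds in finite volume with the same proof. Together with \eqref{Eq:Stiff}, this gives (3).
\end{proof}

\subsection{Identification of the speed}

\begin{proposition}\label{Prop:Helicity}
For every $d\ge1$ and $\beta>0$, $\rho_n\to\Upsilon$ as $n\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: upper bound.}
Take a real $\chi\in\cC$. Apply Lemma~\ref{Lemma:Stiff} (3) with $\varphi(x)=x_1$ and $\zeta_x=\mathbf 1_{\Lambda_n}(x)\tau_x\chi$. Up to $O(n^{d-1})$, the integrand is a sum of $n^d$ translates of a local function whose mean under $\mu$ is $q_{e_1}(\chi)$. Far from the boundary, the local marginals of $\mu^0_{\Lambda_n}$ are uniformly close to those of $\mu$, by (F1). Hence $\limsup\beta\rho_n\le q_{e_1}(\chi)$, and so $\limsup\rho_n\le\Upsilon$.

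\emph{Step 2: conditioning on a grid.}
Fix $n$. Consider the boxes $Q=\Lambda_n+(n+1)y$, $y\in\Z^d$, and let $\cG$ be generated by the angles outside all of them. Given $\cG$, the boxes are independent, with densities bounded above and below in terms of $n$. The Poincar\'e inequality tensorizes, so that $\|F-\mu(F|\cG)\|\le C_n\|\partial F\|$ for all $F\in W$.

Take a non-zero $f\in\cS_0$, and write $X,G,Z$ for $X(f),G(f),Z(f)$. For fixed $K$ we have $\|\partial G\|=O(\eps)$, and therefore
$$\la G,X\ra=\la G,\mu(X|\cG)\ra+O(\eps)\;.$$
By the spectral theorem, $\|G\|^2\le\la G,X\ra$. By Proposition~\ref{Prop:Slow} (1),
\begin{equation}\label{Eq:aK}
\la G,X\ra=\la Z,f_\eps\ra\;\underset{\eps\downarrow0}{\longrightarrow}\;a_K:=\int|\hat f|^2\mu(z_K)\,d\kappa\;,
\end{equation}
and $a_K\uparrow\beta\Upsilon\|Df\|^2$ as $K\uparrow\infty$. The Cauchy-Schwarz inequality then gives
\begin{equation}\label{Eq:Grid}
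\beta\Upsilon\|Df\|^2\le\liminf_{\eps\downarrow0}\|\mu(X|\cG)\|^2\;.
\end{equation}

\emph{Step 3: lower bound.}
Set $\varphi=\eps^{-1}f_\eps$, so that $X=\beta\sum_e\nabla_e\varphi\sin\nabla_e\theta$. By \eqref{Eq:Bochner}, $\|X\|^2=\beta\sum_e\mu(\cos\nabla_e\theta)(\nabla_e\varphi)^2$. An edge meets at most one box. Let $E'$ be the set of edges that meet none. Subtracting the conditional variance, and using \eqref{Eq:Stiff} and Lemma~\ref{Lemma:Stiff} (1), we get
\begin{align*}
\|\mu(X|\cG)\|^2&=\sum_Q\mu\big(\St^\theta_Q(\varphi)\big)+\beta\sum_{e\in E'}\mu(\cos\nabla_e\theta)(\nabla_e\varphi)^2\\
&\le\sum_Q\St^0_Q(\varphi)+\beta\sum_{e\in E'}(\nabla_e\varphi)^2\;.
\end{align*}
Now $\St^0_Q$ is a quadratic form in $\nabla\varphi$. By the symmetries of the cube, its value at $x\mapsto\kappa\cdot x$ is $\beta n^d\rho_n|\kappa|^2$. The last line is thus a Riemann sum, whose limit as $\eps\downarrow0$ is at most $\beta(n+1)^{-d}(n^d\rho_n+Cn^{d-1})\|Df\|^2$. With \eqref{Eq:Grid}, this yields $\Upsilon\le\liminf\rho_n$.
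\end{proof}

\subsection{The phase diagram}

\begin{proposition}\label{Prop:Phases}
If $\beta<\beta_c$, then $\Upsilon=0$. If $d=2$ and $\Upsilon=0$, then $\beta<\beta_c$. If $d\ge3$, then $\Upsilon\ge m^2$.
\end{proposition}

\begin{proof}
\emph{Step 1: the disordered phase.}
Let $b,b'$ range over the edges that leave $\Lambda_n$, with inner endpoint $b^-$ and outer endpoint $b^+$. Set $J_{bb'}=\beta^2\mu^0_{\Lambda_n}(\sin\theta_{b^-}\sin\theta_{b'^-})$. Using \eqref{Eq:Stiff} with $\varphi=0$ in $\Lambda_n$, we see that $\St^0_{\Lambda_n}(\varphi)$ is the sum of a diagonal form and of $-\sum_{b,b'}J_{bb'}\varphi(b^+)\varphi(b'^+)$. It is unchanged when a constant is added to $\varphi$, which determines the diagonal:
$$\St^0_{\Lambda_n}(\varphi)=\frac12\sum_{b,b'}J_{bb'}\big(\varphi(b^+)-\varphi(b'^+)\big)^2\;.$$
By (F2), $\rho_n\le Cn^{-1}\sum_x(1+|x|^2)\mathsf g(x)$. For $\beta<\beta_c$ the sum is finite by (F3), and Proposition~\ref{Prop:Helicity} gives $\Upsilon=0$.

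\emph{Step 2: dimension two.}
Assume that $\Upsilon=0$. Let $\mathsf B_n=[-n,n]^2\cap\Z^2$ and $\mathsf A_n=\mathsf B_{2n}\setminus\mathsf B_n$. Take a smooth function $\psi$, compactly supported in $(-2,2)^2$ and equal to $1$ near $[-1,1]^2$. With $\chi$ as in \eqref{Eq:Corrector}, apply Lemma~\ref{Lemma:Stiff} (3) in $\mathsf A_n$ to
$$\varphi_n(x)=\psi(x/n)\;,\qquad\zeta_x=n^{-1}\sum_jD_j\psi(x/n)\,\tau_x\chi^j\;.$$
All the non-zero terms lie at a distance of order $n$ from the boundary. By (F1),
$$\limsup_{n\to\infty}\St^0_{\mathsf A_n}(\varphi_n)\le\int q_{D\psi(x)}\big(D\psi(x)\cdot\chi\big)dx\le\alpha\|D\psi\|^2\;.$$
As $\alpha$ is arbitrary, Lemma~\ref{Lemma:Stiff} (2) shows that $\cZ^{s\varphi_n}_{\mathsf A_n}/\cZ^0_{\mathsf A_n}\to1$ uniformly over $s\in[-\pi,\pi]$. Let $r_n$ be the mean of $\cos s$ under the density on $[-\pi,\pi]$ proportional to $\cZ^{s\varphi_n}_{\mathsf A_n}$. We have shown that $r_n\to0$.

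Let $x\notin\mathsf B_{2\cdot3^\ell}$, and consider the free measure in a large box. Send to infinity the couplings of all the edges that meet none of the disjoint annuli $\mathsf A_{3^k}$, $0\le k\le\ell$. Each component of the complement of the annuli then carries a single angle. The differences of these angles across the annuli are independent, with the even densities above. By (F1), $\mathsf g(x)\le\prod_{k=0}^\ell r_{3^k}$. Thus $\mathsf g$ decays faster than any power, and $\beta<\beta_c$.

\emph{Step 3: the ordered phase.}
Let $d\ge3$ and $f\in\cS_0$. By (F4),
$$\limsup_{\eps\downarrow0}\|\Theta^\eps(f)\|^2\le\beta^{-1}\int|\hat f(\kappa)|^2|\kappa|^{-2}d\kappa\;.$$
Combining this with \eqref{Eq:Others}, Theorem~\ref{Th:Main} and Fatou's lemma, we find for all $t$
$$m^2\int|\hat f(\kappa)|^2\,\frac{2-2\cos(t\sqrt\Upsilon|\kappa|)}{\Upsilon|\kappa|^2}\,d\kappa\le4\int\frac{|\hat f(\kappa)|^2}{|\kappa|^2}\,d\kappa\;.$$
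If $\Upsilon=0$, the fraction on the left is understood as $t^2$, and letting $t\to\infty$ gives $m=0$. Otherwise we take $t=\pi/\sqrt\Upsilon$ and we let $|\hat f|^2$ concentrate on the unit sphere. This gives $m^2\le\Upsilon$.
\end{proof}

Theorem~\ref{Th:Main} and the last two propositions together prove the prediction of Halperin and Hohenberg for our dynamics.

\begin{theorem}\label{Th:XY}
Consider the XY model on $\Z^d$ at any $\beta>0$, started from $\nu$, and assume \eqref{Eq:gamma}. The helicity modulus $\Upsilon=\lim_n\rho_n$ exists, and $P^\eps$ converges in law in $\mathbb D([0,\infty),\cS')$ to the stationary Gaussian solution \eqref{Eq:Cov} of $\partial_t^2P=\Upsilon\Delta P$. The speed $\sqrt\Upsilon$ vanishes for $\beta<\beta_c$. If $d=2$, it is positive for all $\beta\ge\beta_c$, and it is thus discontinuous at $\beta_c$. If $d\ge3$, it is at least the spontaneous magnetization $m$.
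\end{theorem}

\section{The dynamics without noise}\label{Sec:NoNoise}

We end with the deterministic case $\gamma=0$, in the setting of Section~\ref{Sec:Rotors}. Lemma~\ref{Lemma:Average} (1) is no longer available, and we do not obtain the wave equation. However, Proposition~\ref{Prop:Slow} and \eqref{Eq:Chain} do not involve the noise. They rule out a diffusive transport of angular momentum whenever $\Upsilon$ is not zero. This applies to \eqref{Eq:Newton} for $\beta\ge\beta_c$ if $d=2$, and in the ordered phase if $d\ge3$.

\begin{proposition}
Let $\gamma=0$ and let $f\in\cS_0$ satisfy $\omega f\ne0$. Then there is $t>0$ such that
$$\liminf_{\eps\downarrow0}\;\sup_{s\le t}\|P^\eps_s(f)-P^\eps_0(f)\|>0\;.$$
\end{proposition}

\begin{proof}
Fix $K$ such that the number $a_K$ in \eqref{Eq:aK} is positive, and set $V=\sum_xp_xZ_x(f)$. Then $\|V\|\le CK$, and $\la P^\eps(f),V\ra=\beta^{-1}\la f_\eps,Z(f)\ra$ converges to $a_K/\beta$. Multiply \eqref{Eq:Chain} by $P^\eps_0(f)$ and take expectations. By \eqref{Eq:BoundG} and stationarity,
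$$C\ge t\Big(\la P^\eps(f),V\ra-CK\sup_{s\le t}\|P^\eps_s(f)-P^\eps_0(f)\|\Big)\;,$$
where $C$ does not depend on $t$. It suffices to take $t>C\beta/a_K$.
\end{proof}

\end{document}
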